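\documentclass[12pt,leqno]{article}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R} \def\Z{\mathbb Z} \def\vv{\varepsilon}
\def\Ric{\mathrm{Ric}} \def\Rm{\mathrm{Rm}} \def\Hess{\mathrm{Hess}}
\def\vol{\mathrm{vol}} \def\diam{\mathrm{diam}} \def\tr{\mathrm{tr}}
\def\II{\mathrm{II}} \def\d{\mathrm{d}} \def\e{\mathrm{e}}

\title{{\bf Non-existence of the Ricci flow on a non-collapsed manifold
with positive Ricci curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension $n\ge4$ there is a complete Riemannian manifold with positive Ricci curvature and Euclidean volume growth from which no complete Ricci flow starts, even if the flow is allowed to have unbounded curvature. For $n\ge5$ the manifold can be taken to be $\R^n$. In particular, neither the existence theorem for non-collapsed three-manifolds with Ricci curvature bounded below, nor the existence conjecture for three-manifolds with non-negative Ricci curvature, extends to any higher dimension. Moreover, on closed manifolds of dimension $n\ge4$ with positive Ricci curvature, bounds on volume and diameter give no lower bound for the existence time. The obstruction is a topological upper bound for the existence time of a complete Ricci flow with non-negative scalar curvature.
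\end{abstract}

\section{Introduction}

Let $(M,g_0)$ be a connected complete Riemannian manifold of dimension $n$. A \emph{complete Ricci flow} starting from $g_0$ is a family of complete metrics $g(t)$, smooth on $M\times[0,T]$ for some $T>0$, such that
\begin{equation}\label{e1.1}
\begin{cases}
&\partial_t g(t)=-2\Ric_{g(t)},\ \ t\in[0,T],\\
&g(0)=g_0.
\end{cases}
\end{equation}
No bound on the curvature of $g(t)$ is part of this definition. We write $R$ for the scalar curvature, $B_t(x,r)$ for the balls of $g(t)$, and $\d s_m^2$ for the metric of the unit sphere $S^m\subset\R^{m+1}$. We say that $(M,g_0)$ has \emph{Euclidean volume growth} if there are $x\in M$ and $v>0$ with
\begin{equation}\label{e1.2}
\vol\, B_0(x,r)\ge v r^n,\ \ \ r>0.
\end{equation}
When $\Ric_{g_0}\ge0$, the Bishop--Gromov inequality shows that (\ref{e1.2}) then holds for every $x\in M$, so the manifold is non-collapsed at all points and all scales.

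A solution of (\ref{e1.1}) exists if $M$ is closed, see \cite{H}, if $g_0$ has bounded curvature, see \cite{Sh}, and if $n=2$, see \cite{GT}. For $n\ge3$ and unbounded curvature, the known results mostly assume a lower curvature bound. Existence was proved in \cite{CW} under non-negative complex sectional curvature. For $n=3$, a lower bound on the Ricci curvature and a positive lower bound on the volume of unit balls give a flow whose existence time depends only on these two bounds, see \cite{S2}, \cite{Ho}, \cite{ST}. It is a well known conjecture that for $n=3$ the condition $\Ric_{g_0}\ge0$ alone is enough, see \cite{T1}, \cite{CM}. In higher dimensions the non-collapsed theory has been developed under lower bounds which are stronger than a Ricci bound, see \cite{BCW}, \cite{L} and the survey \cite{T2}, or for metrics which are almost Euclidean in the isoperimetric sense, see \cite{He}.

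In the other direction, a chain of thinner and thinner necks was proposed in \cite[Example 4]{T1} as a manifold without a Ricci flow. Rigorous examples have appeared only recently: in \cite{X}, for $n\ge3$ and $\vv>0$, a complete metric on $\R\times S^{n-1}$ with curvature operator at least $-\vv$ and uniformly positive scalar curvature is shown to admit no complete flow. Such a metric is collapsed at infinity by \cite{BCW}, \cite{L}, and its Ricci curvature is negative somewhere by the splitting theorem.

This leaves the question whether non-negative Ricci curvature guarantees a Ricci flow when $n\ge4$, at least in the non-collapsed case. The condition $\Ric\ge0$ is not preserved by the flow in these dimensions, see \cite{Ma}, so the three-dimensional proofs break down, but that does not rule out a solution. We answer the question in the negative.

\begin{thm}\label{t1.1}
For every $n\ge4$ there is a complete $n$-dimensional manifold $(M,g_0)$ with $\Ric_{g_0}>0$ and Euclidean volume growth from which no complete Ricci flow starts. We can take $M$ to be

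(1) the connected sum of $\R^n$ with infinitely many copies of $S^2\times S^{n-2}$, for any $n\ge4$;

(2) the space $\R^n$, for any $n\ge5$.
\end{thm}

The restriction $n\ge4$ is sharp by \cite{GT} and \cite{Ho}. As far as we know, no example of non-existence with $\Ric\ge0$ has been published, in any dimension and with any volume growth. We do not know whether there is an example on $\R^4$. The same construction gives the following result for closed manifolds, which is false for $n=3$ by \cite{S2}.

\begin{thm}\label{t1.2}
For every $n\ge4$ there are a closed $n$-dimensional manifold $M$, a constant $v>0$ and metrics $g_j$ on $M$ with
\begin{equation*}
\Ric_{g_j}>0,\ \ \ \diam(M,g_j)\le1,\ \ \ \vol(M,g_j)\ge v,
\end{equation*}
such that the maximal existence time of the Ricci flow starting from $g_j$ tends to $0$. For $n\ge5$ we can take $M=S^n$.
\end{thm}

A flow starting from the metric of Theorem \ref{t1.1} could have unbounded curvature, and it would not have to inherit any symmetry of $g_0$. So the analysis of symmetric neckpinches, as in \cite{S1}, \cite{AK}, is not available. We use instead the following estimate, in which $|\d\Psi|$ is the Hilbert--Schmidt norm with respect to $g_0$.

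\begin{thm}\label{t1.3}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow with $R_{g_0}\ge0$. Let $\Psi=(\Psi_1,\dots,\Psi_{k+1}):M\to S^k$ be a smooth map which is constant outside a compact set and is not homotopic to a constant map. If
\begin{equation*}
R_{g_0}\ge\Lambda\ \text{ on }\{\Psi_{k+1}>0\}\ \ \text{for some constant }\ \Lambda\ge4n\sup_M|\d\Psi|^2,
\end{equation*}
then $T<n/\Lambda$.
\end{thm}

If $R_{g_0}\ge\Lambda$ on all of $M$, the classical bound is $T<n/(2\Lambda)$. Theorem \ref{t1.3} says that large scalar curvature is needed only on a region which is wide and topologically essential. The model is the product of a $k$-dimensional ball with a much smaller sphere. A local version is given in Proposition \ref{p2.4}.

To place infinitely many such regions in one manifold, we follow the scheme of cores and necks due to Perelman \cite{P1}. It was used in \cite{Me} to obtain positive Ricci curvature, Euclidean volume growth and infinite topological type, and it was developed further in \cite{CN}, \cite{Bu}. What we add is a core which contains a prescribed thin region, see Proposition \ref{p3.5}.

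The rest of the paper has the following plan. In the second section we prove Theorem \ref{t1.3} and its local version. In the third section we construct the cores. In the fourth section we prove Theorems \ref{t1.1} and \ref{t1.2}. The Appendix contains the proof of the neck lemma, following the method of \cite{CN}.

\section{The upper bound of existence time}

In this section $g(t)$, $t\in[0,T]$, is a complete Ricci flow with $R_{g_0}\ge0$, and $\Box:=\partial_t-\Delta_{g(t)}$. By \cite[Corollary 2.3]{C}, which needs no curvature bound, $R\ge0$ on $M\times[0,T]$.

For $o\in M$ let $\rho(x,t):=d_{g(t)}(o,x)$. This function is continuous, and its sublevel sets are compact in $M\times[0,T]$. Indeed, for $t$ near $t_0$ we have $g(t)\ge g(t_0)/4$ on the relatively compact ball $B_{t_0}(o,3L)$, and hence $B_t(o,L)\subseteq B_{t_0}(o,2L)$. By \cite[Lemma 8.3]{P2}, if $\Ric_{g(t)}\le(n-1)r^{-2}$ on $B_t(o,r)$, then at time $t$
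\begin{equation}\label{e2.1}
\Box\rho\ge-\frac{5(n-1)}{3r}\ \ \ \text{outside }B_t(o,r)
\end{equation}
in the barrier sense. We use (\ref{e2.1}) only at maximum points, where $\rho$ can be replaced by a smooth upper barrier, so we compute as if $\rho$ were smooth.

Fix a smooth convex function $\eta$ on $[0,\infty)$ with $\eta=2$ on $[0,1]$, $\eta(s)=s$ for $s\ge3$, and $\eta''\le1$. Then $0\le\eta'\le1$ and $s\le\eta(s)\le s+2$. The curvature is bounded on the compact set $\{\rho\le1\}$, so by (\ref{e2.1}) there is a constant $C_0$, depending on the flow, such that
\begin{equation}\label{e2.2}
h:=\eta(\rho)+C_0t\ \ \ \text{satisfies}\ \ \ \Box h\ge0,\ \ |\nabla h|\le1.
\end{equation}
Moreover $h$ is positive and proper.

The next lemma localizes the usual estimates for the heat equation by means of $h$. Statements of this kind are known, see \cite{KP} and \cite[Lemma 3.1]{HP}, and the last inequality in (\ref{e2.3}) is a form of the concentration of the heat kernel in \cite{HN}. We include the short proof.

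\begin{lem}\label{l2.1}
(1) If a smooth function $v$ on $M\times[0,T]$ is bounded above, $\Box v\le0$ and $v(\cdot,0)\le0$, then $v\le0$.

(2) Let $\Psi:M\to S^k$ be smooth and constant outside a compact set, and let $A:=\sup_M|\d\Psi|^2$. There is a smooth map $u:M\times[0,T]\to\R^{k+1}$ with $\Box u=0$, $u(\cdot,0)=\Psi$ and
\begin{equation}\label{e2.3}
|u|\le1,\ \ \ |\nabla u|^2\le A,\ \ \ |u|^2\ge1-2At.
\end{equation}
\end{lem}

\begin{proof}
(1) For $\vv>0$ the function $v-\vv(h+t)$ attains its maximum. It is a strict subsolution, so the maximum is attained at $t=0$ and is negative. Now let $\vv\to0$.

(2) Solve the heat equation on the members of a smooth compact exhaustion of $M$, with initial and boundary values $\Psi$. The solutions have norm at most $1$. By interior parabolic estimates a subsequence converges, locally smoothly on $M\times[0,T]$, to a solution $u$ with $|u|\le1$. Along the Ricci flow we have
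\begin{equation*}
\Box|u|^2=-2|\nabla u|^2,\ \ \ \ \Box|\nabla u|^2=-2|\nabla^2u|^2.
\end{equation*}
Let $\phi:=1-\vv h$. By (\ref{e2.2}), $\Box\phi\le0$ and $|\nabla\phi|\le\vv$. So on $\{\phi>0\}$,
\begin{equation*}
\begin{split}
\Box\big(\phi^2|\nabla u|^2\big)&\le-2\phi^2|\nabla^2u|^2-2|\nabla\phi|^2|\nabla u|^2+8\phi|\nabla\phi||\nabla u||\nabla^2u|\\
&\le6\vv^2|\nabla u|^2.
\end{split}
\end{equation*}
Hence $\phi^2|\nabla u|^2+3\vv^2|u|^2$ is a subsolution there. It is at most $A+3\vv^2$ at the points of the compact set $\{\phi\ge0\}$ where $t=0$ or $\phi=0$, so it is at most $A+3\vv^2$ on the whole set. Letting $\vv\to0$ we get $|\nabla u|^2\le A$. The last inequality in (\ref{e2.3}) follows from (1) applied to $1-|u|^2-2At$.
\end{proof}

The following estimate is the classical necessary condition for the solvability of a semilinear heat equation, see \cite{F}, \cite{W}, applied to the scalar curvature. For closed flows the corresponding integral bound appears in \cite{B}.

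\begin{lem}\label{l2.2}
Let $\Psi$ and $u$ be as in Lemma \ref{l2.1}. If $R_{g_0}\ge\Lambda>0$ on $\{\Psi_{k+1}>0\}$, then
\begin{equation*}
u_{k+1}(x,t)<\frac{n}{2\Lambda t},\ \ \ x\in M,\ t\in(0,T].
\end{equation*}
\end{lem}

\begin{proof}
Let $w:=R/(1+\frac{2t}nR)$, so that $0\le w<\frac n{2t}$. As a function of $R\ge0$, $w$ is increasing and concave. Since $\Box R=2|\Ric|^2\ge\frac2nR^2$,
\begin{equation*}
\Box w\ge\Big(1+\frac{2t}nR\Big)^{-2}\Big(\Box R-\frac2nR^2\Big)\ge0.
\end{equation*}
At $t=0$ we have $\Lambda\Psi_{k+1}\le R_{g_0}=w$ on $M$. By Lemma \ref{l2.1} (1), $\Lambda u_{k+1}\le w$ for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t1.3}$]
Since $\Psi$ is not constant, $\Lambda>0$. Suppose $T\ge t_0:=n/\Lambda$. By (\ref{e2.3}), $|u|^2\ge1/2$ for $t\le t_0$, so $u/|u|$ is a homotopy of maps from $M$ to $S^k$. Its value at time $t_0$ is not homotopic to a constant, and is therefore surjective. Thus there is $x\in M$ with
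\begin{equation}\label{e2.4}
u_{k+1}(x,t_0)=|u(x,t_0)|\ge\frac1{\sqrt2}.
\end{equation}
This contradicts Lemma \ref{l2.2}, which gives $u_{k+1}(\cdot,t_0)<1/2$.
\end{proof}

On $\R^n$ every map is homotopic to a constant, so for Theorem \ref{t1.1} (2) we need a relative version. It uses the pseudolocality theorem of \cite{P2}, which has been extended to arbitrary complete flows in the recent preprint \cite{HP}. For an open set $\Omega\subseteq M$ and $\tau>0$ let
\begin{equation*}
\mu(\Omega,\tau):=\inf\int_\Omega\big(4\tau|\nabla\varphi|^2+\tau R\varphi^2-\varphi^2\log\varphi^2\big)\,\d\vol-n-\frac n2\log(4\pi\tau),
\end{equation*}
where everything refers to $g_0$ and the infimum is over $0\le\varphi\in C_0^\infty(\Omega)$ with $\int\varphi^2\,\d\vol=1$. Then \cite[Theorem 1.1]{HP} reads as follows.

\begin{enumerate}
\item[(P)] For $\alpha\in(0,\frac1{100n})$ there is $\delta_0=\delta_0(n,\alpha)>0$ such that, for any complete Ricci flow on $M\times[0,T]$ and any $o\in M$, if $\mu\big(B_0(o,\delta_0^{-1}\sqrt\tau),\tau\big)\ge-\delta_0^2$ for all $\tau\in(0,T]$, then $|\Rm|_{g(t)}\le\alpha/t$ on $B_t(o,\alpha^{-1}\sqrt t)$ for all $t\in(0,T]$.
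\end{enumerate}

We call $o\in M$ an \emph{$r$-regular} point if the injectivity radius of $g_0$ at $o$ is at least $r$, and the sectional curvatures of $g_0$ lie in $[-r^{-2},r^{-2}]$ on $B_0(o,r)$.

\begin{lem}\label{l2.3}
There is $c_n>0$, depending only on $n$, with the following property. If $\Psi,A,u$ are as in Lemma \ref{l2.1}, $A>0$, and $o$ is $r$-regular, then
\begin{equation*}
|u(o,t)-\Psi(o)|\le5n\sqrt{At},\ \ \ 0\le t\le T\wedge c_nr^2.
\end{equation*}
\end{lem}

\begin{proof}
We may assume $T\le c_nr^2$. Take $\alpha=\frac1{200n}$ in (P), and fix $\vv>0$ with $n\log(1-\vv)\ge-\delta_0^2$. If $c_n$ is small, then by the Rauch comparison theorem $g_0$ is so close to the Euclidean metric, in normal coordinates on $B:=B_0(o,\delta_0^{-1}\sqrt{c_n}\,r)$, that domains in $B$ satisfy the isoperimetric inequality with $1-\vv$ times the Euclidean constant. Symmetrization, the Euclidean log-Sobolev inequality and $R_{g_0}\ge0$ give $\mu(B,\tau)\ge n\log(1-\vv)$ for all $\tau>0$. So (P) applies, and $\Ric_{g(t)}\le(n-1)/t$ on $B_t(o,\sqrt t)$ for $t\in(0,T]$.

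Let $b:=\sqrt t\,\eta(\rho/\sqrt t)+4n\sqrt t$. It extends continuously to $t=0$ with $b(\cdot,0)=\rho(\cdot,0)$. By (\ref{e2.1}) with radius $\sqrt t$, and since $\eta(s)-s\eta'(s)\ge0$,
\begin{equation*}
\Box b\ge\frac1{\sqrt t}\Big(-\frac{5(n-1)}3-1+2n\Big)>0,\ \ \ t>0.
\end{equation*}
For a unit vector $\xi\in\R^{k+1}$, the function $\langle u-\Psi(o),\xi\rangle-\sqrt A\,b$ is a strict subsolution for $t>0$, and it attains its maximum because $b$ is proper. It is non-positive at $t=0$, as $\Psi$ is $\sqrt A$-Lipschitz. Hence it is non-positive everywhere. Since $b(o,t)=(4n+2)\sqrt t\le 5n\sqrt t$, the lemma follows.
\end{proof}

Let $e:=(0,\dots,0,1)\in S^k$, and let $D^k$ be the closed $k$-dimensional disc.

\begin{prp}\label{p2.4}
Let $\Psi:M\to S^k$ be smooth and constant outside a compact set, and suppose $R_{g_0}\ge\Lambda$ on $\{\Psi_{k+1}>0\}$ for some $\Lambda\ge30n^3\sup_M|\d\Psi|^2$. Let $\sigma:D^k\to M$ be a continuous map such that

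(1) $\Psi\circ\sigma=-e$ on $\partial D^k$, and the induced map $D^k/\partial D^k\to S^k$ has non-zero degree;

(2) every point of $\sigma(\partial D^k)$ is $r$-regular, where $c_nr^2\ge n/\Lambda$.

\noindent Then $T<n/\Lambda$.
\end{prp}

\begin{proof}
Suppose $T\ge t_0:=n/\Lambda$. As before, $|u|^2\ge1/2$ for $t\le t_0$. By Lemma \ref{l2.3}, $|u+e|\le5/\sqrt{30}<1$ on $\sigma(\partial D^k)\times[0,t_0]$, so $u_{k+1}<0$ there. Hence $(u/|u|)(\sigma(\cdot),t)$ is a homotopy of maps of pairs
\begin{equation*}
(D^k,\partial D^k)\longrightarrow(S^k,S^k\setminus\{e\}).
\end{equation*}
By (1) these maps are non-zero on the $k$-th relative homology, so each of them takes the value $e$. We obtain (\ref{e2.4}) again, which contradicts Lemma \ref{l2.2}.
\end{proof}

\section{Metrics with positive Ricci curvature}

The second fundamental form $\II$ of a boundary is taken with respect to the outer normal, so that it is positive for a Euclidean ball. For a warped product $\gamma+a^2\d s_p^2$ over a manifold $(B,\gamma)$, the mixed components of the Ricci tensor vanish, and the others are
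\begin{equation}\label{e3.1}
\begin{split}
&\Ric=\Ric_\gamma-p\,\frac{\Hess_\gamma a}{a}\ \ \ \text{on }TB,\\
&\Ric(V,V)=(p-1)\frac{1-|\nabla a|^2}{a^2}-\frac{\Delta_\gamma a}a\ \ \ \text{for unit }V\text{ tangent to }S^p.
\end{split}
\end{equation}
All the gluing maps below are isotopic to orthogonal maps, or to products of such maps, in the obvious parametrizations of the spheres involved. So no exotic smooth structure arises.

We use two known tools. The first is the gluing lemma of \cite{P1}; for detailed proofs see \cite{BWW}, \cite{RW}.

\begin{lem}\label{l3.1}(\cite{P1})
Let $N_1,N_2$ have $\Ric>0$, and let two compact boundary components of them be identified by an isometry under which $\II_1+\II_2>0$. Then $N_1\cup N_2$ has a smooth metric with $\Ric>0$ which is arbitrarily $C^0$-close to the given metrics, and equals them outside an arbitrarily small neighbourhood of the common boundary.
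\end{lem}

The second is a version of the neck constructions in \cite{P1}, \cite{CN}, \cite{Bu}. We prove it in the Appendix.

\begin{lem}\label{l3.2}
Let $Y$ be a closed connected manifold of dimension $d\ge2$, and let $0<\lambda<\lambda'$. Let $h_\tau$, $\tau\in[0,1]$, be a smooth path of metrics on $Y$ with the same volume and with $\Ric_{h_\tau}>(d-1)\lambda^2h_\tau$. Then on some $[t_0,t_1]\times Y$ there is a metric $\d t^2+g_t$ with $\Ric>0$ such that

(1) $g_{t_0}=h_0$, and the principal curvatures of this boundary component are larger than $-\lambda'$;

(2) $g_{t_1}=m^2h_1$ for some $m>0$, up to a diffeomorphism isotopic to the identity, and the principal curvatures of this boundary component are larger than $\lambda/m$.
\end{lem}

We will glue into vertices of convex hypersurfaces. Let $d\ge2$ and $K\ge1$. A \emph{$K$-thin cone} is a subset of $\R^{d+2}$ which, in some orthonormal coordinates $(s,z,y)\in\R\times\R^d\times\R$, has the form
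\begin{equation}\label{e3.2}
C=\Big\{y\ge\kappa s+\sqrt{K^2|z|^2+\theta^2s^2}\Big\},\ \ \ |\kappa|\le1,\ \ 0<\theta\le1.
\end{equation}
Let $h_C$ be the induced metric on its link $\partial C\cap S^{d+1}\cong S^d$. A point $q$ of a hypersurface $\Sigma\subset\R^{d+2}$ is a \emph{$K$-thin vertex} if, as $\vv\to0$, $\vv^{-1}(\Sigma-q)$ converges smoothly on compact subsets of $\R^{d+2}\setminus\{0\}$ to the boundary of a $K$-thin cone.

\begin{lem}\label{l3.3}
For every $K$-thin cone $C$, the volume of $h_C$ is at most $c(d)K^{1-d}$. Moreover, there is a smooth path of metrics $h_\tau$ on $S^d$, with the same volume and with sectional curvatures larger than $1$, such that $h_0$ is round and $h_1=h_C$.
\end{lem}

\begin{proof}
The volume of $h_C$ is $d+1$ times the area of the part of $\partial C$ in the unit ball. This part is the graph of a function with gradient at most $K+1$ over a subset of $\{|s|\le1,\ |z|\le2/K\}$. This gives the first assertion.

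The set $C$ is one half of the cone where a quadratic form of signature $(1,d+1)$ is non-negative. So in suitable orthonormal coordinates
$$C=\Big\{y\ge\Big(\sum_{i=1}^{d+1}a_i^2x_i^2\Big)^{1/2}\Big\},\ \ \ a_i>0.$$
Replacing $a_i$ by $\tau a_i+(1-\tau)\min_ja_j$, we get cones $C_\tau\supseteq C$, where $C_0$ is round and $C_1=C$. We identify their links with $S^d$ through $x/|x|$. The links are central projections of ellipsoids, so they have positive definite second fundamental form in $S^{d+1}$, and sectional curvatures larger than $1$ by the Gauss equation. By Crofton's formula, the volume of the link of $C_\tau$ is proportional to the measure of the set of great circles which meet $C_\tau$. Hence it is at least the volume of $h_C$. We rescale each link so that its volume equals that of $h_C$. The factors are at most $1$, so the curvatures stay larger than $1$.
\end{proof}

In the next lemma the factor $S^p$ is omitted when $p=0$.

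\begin{lem}\label{l3.4}
Let $d\ge2$ and $p\ge0$. Let $(Q,g_Q)$ be compact with $\Ric>0$, and suppose that $\partial Q$ is strictly convex and isometric to a product $S^d\times S^p$ of round spheres. Let $X$ be a compact subset of the interior of $Q$. Then there is $K\ge1$ such that, for every $K$-thin cone $C$, there are constants $\ell,c>0$ with the following property.

Let $Z_\vv$ be manifolds with $\Ric>0$, each with a boundary component $S^d\times S^p$ whose metric $h^\vv$ and second fundamental form $\II^\vv$ satisfy
\begin{equation}\label{e3.3}
h^\vv\to h_C+\ell^2\d s_p^2,\ \ \ \II^\vv\to-h_C\ \ \ \text{smoothly as }\vv\to0.
\end{equation}
Then for small $\vv$, $Z_\vv\cup Q$ has a metric with $\Ric>0$ which equals $c^2g_Q$ on $X$, and equals the metric of $Z_\vv$ outside an arbitrarily small neighbourhood of $Q$. The diameter of $Q$ in this metric is bounded independently of $\vv$.
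\end{lem}

\begin{proof}
Rescale $Q$ so that the factor $S^d$ of its boundary has radius $1$, and let $\nu>0$ be smaller than all principal curvatures of $\partial Q$. By Lemma \ref{l3.3} we can choose $K$ so that, for every $K$-thin cone, the round metric $h_0$ has radius $\varrho<\nu$. Multiply lengths in $Q$ by $\varrho$. Then the boundary metric is $h_0+\ell_0^2\d s_p^2$ for some $\ell_0>0$, and the principal curvatures are larger than $\lambda':=\nu/\varrho>1$.

Let $\gamma=\d t^2+g_t$ be given by Lemma \ref{l3.2} for the path of Lemma \ref{l3.3}, with $\lambda=1$ and this $\lambda'$. If $p\ge1$, we put on $[t_0,t_1]\times S^d\times S^p$ the metric
\begin{equation*}
\gamma+a(t)^2\d s_p^2,\ \ \ \ a(t):=\ell_0+\delta\big(\e^{-bt_0}-\e^{-bt}\big),\ \ \ b>\max|\Delta_\gamma t|.
\end{equation*}
Then $\Delta_\gamma a=\delta b\,\e^{-bt}(\Delta_\gamma t-b)<0$, so by (\ref{e3.1}) this metric has $\Ric>0$ for small $\delta>0$. Its principal curvatures in the directions of $S^p$ are $O(\delta)$ at $t=t_0$ and positive at $t=t_1$. By Lemma \ref{l3.1} we can attach it to $Q$ as a collar along $t=t_0$. After dividing lengths by $m$, we get a metric on $Q$ with $\Ric>0$ which is a constant multiple $c^2g_Q$ on $X$. Its boundary metric is $h:=h_C+\ell^2\d s_p^2$ for some $\ell>0$, and $\II-h_C$ is positive definite on $\partial Q$.

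Near $\partial Q$ write this metric in Fermi coordinates, and add to it $\chi\cdot(h^\vv-h)$, where $\chi$ is a fixed cut-off function of the distance to $\partial Q$, equal to $1$ near $\partial Q$ and to $0$ on $X$. The boundary metric becomes $h^\vv$. By (\ref{e3.3}), for small $\vv$ we still have $\Ric>0$, and $\II+\II^\vv>0$. Lemma \ref{l3.1} completes the proof.
\end{proof}

If $q$ is a $K$-thin vertex of $\Sigma$, then $\vv^{-1}\big(\Sigma\setminus B(q,\vv)\big)$ satisfies (\ref{e3.3}) with $p=0$, where $B(q,\vv)$ is the Euclidean ball. To produce vertices we use the following fact. If $\psi$ is a smooth function, $z$ is a linear map and $W:=\sqrt{b^2|z|^2+\psi^2}$, then by the chain rule and the convexity of the Euclidean norm,
\begin{equation}\label{e3.4}
\Hess\,W\ge\frac\psi W\,\Hess\,\psi\ \ \ \text{on }\{W>0\},\ \ \text{where }\Big|\frac{\psi}{W}\Big|\le1.
\end{equation}

Now we change the boundary $S^d\times S^p$ into a round sphere. In the terminology of \cite{Bu}, the result is a core metric. Surgery along a thin sphere in positive Ricci curvature goes back to \cite{SY}. Here we do it along a sphere of vertices, which allows $\partial Q$ to be convex by an arbitrarily small amount.

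\begin{prp}\label{p3.5}
Let $Q$ and $X$ be as in Lemma \ref{l3.4}, with $d\ge2$, $p\ge1$ and $n=d+p+1$. Let $N$ be obtained from the closed manifold $Q\cup(S^d\times D^{p+1})$ by removing an open $n$-disc from the second piece. Then $N$ has a metric with $\Ric>0$ and with round, strictly convex boundary, which is a constant multiple of $g_Q$ on $X$.
\end{prp}

\begin{proof}
(a) Let $K$ be given by Lemma \ref{l3.4}. For $(r,x,z)\in\R\times\R\times\R^d$ define
\begin{equation}\label{e3.5}
f:=r^2+x^2+|z|^2+\sqrt{4K^2|z|^2+\psi^2},\ \ \ \ \psi:=\frac{r^2-x^2}2,
\end{equation}
and let $\Sigma:=\{f=1\}$. The function $f$ is smooth outside $\{z=0,\ |r|=|x|\}$, and there, by (\ref{e3.4}),
\begin{equation}\label{e3.6}
\Hess f\ge\mathbf I,\ \ \ \ \partial_rf\ge r\ \text{ for }r\ge0.
\end{equation}
Also $f$ has positive derivative along every ray from the origin. So $\Sigma$ is a radial graph over $S^{d+1}$, smooth except at the four points $(\pm1,\pm1,0)/\sqrt2$. Near $q:=(1,1,0)/\sqrt2$ put $\sqrt2\,r=1+s-y$ and $\sqrt2\,x=1-s-y$. The equation $f=1$ becomes
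\begin{equation*}
2y=\sqrt{4K^2|z|^2+s^2(1-y)^2}+s^2+y^2+|z|^2.
\end{equation*}
By the implicit function theorem, $q$ is a $K$-thin vertex, whose cone $C$ has $\kappa=0$ and $\theta=1/2$. Let $\ell$ be the constant of Lemma \ref{l3.4} for this cone.

(b) For $\beta>0$ let $F_\beta(r):=\beta\arctan(r/\beta)$. We regard $r$ as the radial coordinate of $\R^{p+1}$, and put on $\R^{n+1}=\R^{p+1}\times\R\times\R^d$ the metric
\begin{equation*}
G_\beta:=\d r^2+F_\beta(r)^2\d s_p^2+\d x^2+|\d z|^2.
\end{equation*}
The function $F_\beta$ is odd with $F_\beta'(0)=1$, and $0<F_\beta'\le1$, $F_\beta''\le0$ for $r\ge0$. So $G_\beta$ is smooth and has non-negative sectional curvature. Since $f$ depends on $r$ only through $r^2$, it defines a function on $\R^{n+1}$, smooth outside $\{z=0,\ r=|x|\}$. Its $G_\beta$-Hessian is the direct sum of $\Hess f$ and of the multiple $\partial_rf\cdot F_\beta'/F_\beta$ of the metric in the directions of $S^p$. By (\ref{e3.6}) it is positive definite. This holds also at $r=0$, because $rF_\beta'/F_\beta\to1$ as $r\to0$.

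Let $E:=\{f=1,\ x\ge0\}\subset\R^{n+1}$, with the metric induced by $G_\beta$. Radial projection identifies $E$ with a hemisphere of $S^n$. It is smooth except along the standard $p$-sphere $\Gamma:=\{r=x=1/\sqrt2,\ z=0\}$ in its interior. By the Gauss equation, $E\setminus\Gamma$ has positive sectional curvature. The boundary $\partial E$ is totally geodesic, because it is the fixed set of the reflection $x\mapsto-x$ of $\{f=1\}$.

The metric of $\partial E$ is connected to a round metric through metrics of positive sectional curvature. To see this, for $\tau\in[0,1]$ multiply the square root in (\ref{e3.5}) by $1-\tau$, and replace $F_\beta(r)$ by $(1-\tau)F_\beta(r)+\tau r$. The argument above applies to each of the resulting smooth hypersurfaces of $\{x=0\}$, and for $\tau=1$ we get the unit sphere.

(c) Where $r>0$, $E$ is a warped product over a part of $\Sigma$, with fibre $S^p$ and warping function $F_\beta(r)$. For small $\vv>0$ choose $\beta=\beta(\vv)$ such that $F_\beta(1/\sqrt2)=\ell\vv$. Then $\beta\to0$ as $\vv\to0$, and
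\begin{equation*}
\vv^{-1}F_\beta(r)=\ell\,\frac{\arctan(r/\beta)}{\arctan\big(1/(\sqrt2\beta)\big)}\longrightarrow\ell
\end{equation*}
smoothly near $r=1/\sqrt2$. Let $Z_\vv$ be obtained from $E$ by removing the points which lie over $B(q,\vv)$, and dividing lengths by $\vv$. By (a), its new boundary component satisfies (\ref{e3.3}). We fix a small $\vv$ and glue in $Q$ by Lemma \ref{l3.4}. The complement of a tubular neighbourhood of $\Gamma$ in $S^n$ is $S^d\times D^{p+1}$, so the resulting manifold is $N$. It has $\Ric>0$, and its boundary is a rescaled copy of $\partial E$.

(d) Let $\zeta$ be a smooth function supported near $\partial N$, which equals the distance to $\partial N$ in a smaller neighbourhood. Multiply the metric by $\e^{-2\delta\zeta}$ with $\delta>0$ small. This keeps $\Ric>0$ and the boundary metric, and makes all principal curvatures equal to $\delta$. Rescale the path in (b) so that it starts at the metric of $\partial N$ and has constant volume. It satisfies the assumption of Lemma \ref{l3.2} for some $0<\lambda<\lambda'<\delta$. By Lemma \ref{l3.1} we attach the resulting neck to $N$ as a collar. The new boundary is round and strictly convex.
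\end{proof}

\section{Non-existence of the Ricci flow}

We first construct the region which stops the flow. It is a small two-sphere over a wide disc. The sphere grows slowly towards the boundary of the disc, so that Proposition \ref{p2.4} can be applied.

\begin{lem}\label{l4.1}
For every $n\ge4$ there are a metric $g_Q$ on $Q=D^{n-2}\times S^2$ and a compact domain $X$ in the interior of $Q$ such that

(1) $\Ric>0$, and $\partial Q$ is strictly convex and isometric to a product $S^{n-3}\times S^2$ of round spheres;

(2) if a complete $n$-dimensional manifold $(M,g_0)$ with $R_{g_0}\ge0$ contains a domain isometric to $(X,c^2g_Q)$, then every complete Ricci flow on $M\times[0,T]$ starting from $g_0$ has $T<c^2$.
\end{lem}

\begin{proof}
Let $k:=n-2\ge2$, and let $r:=|x|$ for $x\in\R^k$. Let
\begin{equation*}
\gamma:=(1+r^2)\d r^2+r^2\d s_{k-1}^2,\ \ \ \ \omega(r):=(1+r^2)^{1/8}.
\end{equation*}
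Fix $r_0\ge1$ with $\omega(r_0)^2\ge8n/c_n$, where $c_n$ is the constant in Lemma \ref{l2.3}. For a small $\delta>0$, to be chosen depending only on $n$, let
\begin{equation*}
Q:=\{r\le r_0+2\}\times S^2,\ \ \ X:=\{r\le r_0+1\}\times S^2,\ \ \ g_Q:=\gamma+\delta^2\omega^2\d s_2^2.
\end{equation*}

(1) The metric $\gamma$ is that of the graph of $r^2/2$, whose principal curvatures are $(1+r^2)^{-3/2}$, once, and $(1+r^2)^{-1/2}$. So $\Ric_\gamma\ge(1+r^2)^{-2}\gamma$. The radial and the tangential eigenvalues of $\omega^{-1}\Hess_\gamma\omega$ are
\begin{equation*}
\frac{4-7r^2}{16(1+r^2)^3}\ \ \ \text{and}\ \ \ \frac1{4(1+r^2)^2},
\end{equation*}
and both are at most $\frac14(1+r^2)^{-2}$. Also $|\nabla\omega|\le\omega/4$. By (\ref{e3.1}), the Ricci curvature of $g_Q$ is at least $\frac12(1+r^2)^{-2}$ in the directions of $\R^k$, and at least $(\delta\omega)^{-2}-n$ in the directions of $S^2$. For small $\delta$ the latter is at least $\frac12(\delta\omega)^{-2}$ on $Q$. Hence $\Ric>0$, and
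\begin{equation}\label{e4.1}
R\ge(\delta\omega)^{-2}\ge\Lambda:=\frac1{2\delta^2}\ \ \ \text{on }\{r\le1\}.
\end{equation}
The boundary is a product of round spheres. It is strictly convex, since $r$ and $\omega$ have positive derivatives there.

(2) By parabolic rescaling we may assume $c=1$. Fix a smooth map $\Psi^0:\R^k\to S^k$ of degree one which equals $-e$ on $\{r\ge1\}$. Define $\Psi:M\to S^k$ as $\Psi^0(x)$ on $X$ and as $-e$ elsewhere. Since $\gamma$ dominates the Euclidean metric, $|\d\Psi|$ is bounded independently of $\delta$. So $\Lambda\ge30n^3\sup|\d\Psi|^2$ for small $\delta$. By (\ref{e4.1}), $R_{g_0}\ge\Lambda$ on $\{\Psi_{k+1}>0\}$.

Let $\sigma$ be the inclusion of the disc $\{r\le r_0\}\times\{\mathrm{pt}\}$. It satisfies condition (1) of Proposition \ref{p2.4}. As $\delta\to0$, the metric $(\delta\omega(r_0))^{-2}g_Q$, based at a point with $r=r_0$, converges smoothly to the product of $\R^k$ with the unit sphere $S^2$. So for small $\delta$ all these points are $r_1$-regular with $r_1:=\delta\omega(r_0)/2$, and the balls concerned lie in $X$. By the choice of $r_0$, $c_nr_1^2\ge2n\delta^2=n/\Lambda$. Proposition \ref{p2.4} gives $T<2n\delta^2$, which is less than $1$ for small $\delta$.
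\end{proof}

We can apply Proposition \ref{p3.5} to this $Q$ in two ways, according to which factor of $\partial Q=S^{n-3}\times S^2$ plays the role of $S^d$.
\begin{enumerate}
\item[(N1)] For $n\ge4$ take $(d,p)=(2,n-3)$. Then $Q\cup(S^2\times D^{n-2})=S^2\times S^{n-2}$, and $N$ is this manifold with a disc removed.
\item[(N2)] For $n\ge5$ take $(d,p)=(n-3,2)$. Then $Q\cup(S^{n-3}\times D^3)=S^n$, and $N$ is a disc.
\end{enumerate}
In both cases $N$ has $\Ric>0$, its boundary is round and strictly convex, and its interior contains a rescaled copy of $(X,g_Q)$. From now on, $K$ is the constant given by Lemma \ref{l3.4} for $N$ and this copy of $X$, with $d=n-1$ and $p=0$.

\begin{proof}[Proof of Theorem $\ref{t1.1}$]
(a) Let $\psi(s):=a\,\e^{-s^2}\sin s$, where $a>0$ is so small that $|\psi'|\le1$ and $|\psi''(s)|<(1+s^2)^{-3/2}$ on $\R$. For $(s,z)\in\R\times\R^{n-1}$ define
\begin{equation*}
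U(s,z):=\sqrt{1+s^2}+\sqrt{1+|z|^2}+\sqrt{K^2|z|^2+\psi(s)^2},
\end{equation*}
and let $\Sigma\subset\R^{n+1}$ be the graph of $U$. The function $U$ is Lipschitz on $\R^n$, and it is smooth except at the points $(j\pi,0)$, $j\in\Z$. Away from these points, (\ref{e3.4}) gives
\begin{equation*}
\Hess\,U\ge\big((1+s^2)^{-3/2}-|\psi''(s)|\big)\d s^2+(1+|z|^2)^{-3/2}|\d z|^2>0.
\end{equation*}
So the smooth part of $\Sigma$ has positive sectional curvature. Let $q_j\in\Sigma$ be the point over $(j\pi,0)$. As $\vv\to0$,
\begin{equation*}
\vv^{-1}\big(U(j\pi+\vv s,\vv z)-U(j\pi,0)\big)\longrightarrow\kappa_js+\sqrt{K^2|z|^2+\theta_j^2s^2}
\end{equation*}
locally smoothly away from the origin, where $\kappa_j=j\pi/\sqrt{1+j^2\pi^2}$ and $\theta_j=|\psi'(j\pi)|\in(0,1]$. Thus every $q_j$ is a $K$-thin vertex.

(b) For each $j$ we apply Lemma \ref{l3.4} to $N$ and to
$$Z_\vv:=\vv^{-1}\big(\Sigma\cap B(q_j,1)\setminus B(q_j,\vv)\big),$$
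and then multiply lengths by $\vv$. This replaces $\Sigma\cap B(q_j,\vv)$ by a copy of $N$, keeps $\Ric>0$, and does not change the metric outside $B(q_j,2\vv)$. The copy of $N$ contains $(X,\vv^2c(j)^2g_Q)$, where $c(j)$ does not depend on $\vv$. We choose $\vv=\vv_j<1/4$ so small that the lemma applies and $\vv_jc(j)\le(1+|j|)^{-1}$. The balls $B(q_j,1)$ are disjoint, so we obtain a smooth manifold $(M,g_0)$ with $\Ric_{g_0}>0$. It is the manifold in (1) in the case (N1), and it is $\R^n$ in the case (N2).

(c) Let $V_j$ be the compact part of $M$ which replaces $\Sigma\cap\overline{B(q_j,1)}$. A curve needs length at least $1/2$ to go from the modified part of $V_j$ to $\partial V_j$. So a curve of finite length eventually stays either in a single $V_j$ or in the unmodified part, which is a closed subset of $\R^{n+1}$. Hence $(M,g_0)$ is complete.

The part of $\Sigma$ over the half-space $\{z_1\ge1\}$ has not been changed. Since $U$ is Lipschitz, this part is bi-Lipschitz to a Euclidean half-space. This gives (\ref{e1.2}) at its points.

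(d) Suppose there is a complete Ricci flow on $M\times[0,T]$ starting from $g_0$. By Lemma \ref{l4.1} (2), $T<(1+|j|)^{-2}$ for every $j\in\Z$. This is impossible for $T>0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t1.2}$]
Let $\Sigma=\{f=1\}\subset\R^{n+1}$, where $f$ is given by (\ref{e3.5}) with $d=n-1$ and with the present $K$. By step (a) in the proof of Proposition \ref{p3.5}, $\Sigma$ is a sphere with four $K$-thin vertices, and it has positive sectional curvature elsewhere. As above, for small $\vv$ we replace the $\vv$-neighbourhoods of the vertices by copies of $N$, using (N1) if $n=4$ and (N2) if $n\ge5$. We get metrics $g^\vv$ with $\Ric>0$ on the connected sum of four copies of $S^2\times S^2$, respectively on $S^n$.

The volume of $g^\vv$ is at least half the area of $\Sigma$ for small $\vv$. Near a vertex $q$, the gradient of $|\cdot-q|$ on $\Sigma$ has norm close to $1$. So every remaining point of $\Sigma$ can be joined to a fixed compact connected smooth part of $\Sigma$ by a curve of bounded length which moves away from the vertices. The inserted pieces have diameter $O(\vv)$. Hence the diameters of $g^\vv$ are bounded. By Lemma \ref{l4.1} (2), the existence time of the flow starting from $g^\vv$ is $O(\vv^2)$. A rescaling by a fixed factor completes the proof.
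\end{proof}

\begin{Remark}
In the case (N1), the disc $\sigma$ in the proof of Lemma \ref{l4.1} is part of a sphere $\{\mathrm{pt}\}\times S^{n-2}\subset N$ on which $\Psi$ has degree $\pm1$. So Theorem \ref{t1.3} can be used in place of Proposition \ref{p2.4}. Hence Theorem \ref{t1.1} (1), and with it the non-existence in every dimension $n\ge4$, does not depend on the pseudolocality theorem {\rm(P)}. That theorem is needed only for the examples on $\R^n$ and $S^n$.
\end{Remark}

\section{Appendix}

We prove Lemma \ref{l3.2} by the method of \cite{CN}: the link of a cone is deformed slowly with its volume form fixed, and a slight concavity of the radius absorbs the errors. Since we need the boundary conditions in a specific form, and also the case $d=2$, we give the details.

\begin{proof}[Proof of Lemma $\ref{l3.2}$]
By Moser's theorem, after pulling back by an isotopy starting at the identity, we may assume that all $h_\tau$ have the same volume form. After a reparametrization, $h_\tau$ is independent of $\tau$ near $0$ and near $1$. By compactness there are $\lambda<\lambda_1<\lambda_0<\lambda'$ and $\kappa>0$ such that
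\begin{equation}\label{e5.1}
\Ric_{h_\tau}\ge\big((d-1)\lambda_0^2+\kappa\big)h_\tau,\ \ \ \tau\in[0,1].
\end{equation}
For a large $L$ and $t\in[1,\e^L]$ let $\tau(t):=L^{-1}\log t$, and define $f$ by
\begin{equation*}
f(1)=\lambda_0,\ \ \ \ f'(t)=\lambda_0-(\lambda_0-\lambda_1)\tau(t).
\end{equation*}
Then $\lambda_1\le f'\le\lambda_0$, $\lambda_1t\le f\le\lambda_0t$ and $f''=-(\lambda_0-\lambda_1)/(Lt)$. Consider the metric $\d t^2+g_t$ with $g_t:=f(t)^2h_{\tau(t)}$. The shape operator of the slices is
\begin{equation*}
S=\frac12g_t^{-1}\partial_tg_t=\frac{f'}f\,\mathbf I+S_0,\ \ \ \ S_0:=\frac1{2Lt}\,h_\tau^{-1}\partial_\tau h_\tau.
\end{equation*}
Since the volume form is fixed, $\tr\,S_0=0$. With norms and derivatives taken with respect to $g_t$, and with constants $C_i>0$ independent of $L\ge1$ and $t$,
\begin{equation*}
|S_0|\le\frac{C_1}{Lt},\ \ \ \ |\partial_tS_0|+|\nabla S_0|\le\frac{C_1}{Lt^2}.
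\end{equation*}
Let $V$ be a unit vector tangent to a slice. The Riccati, Codazzi and Gauss equations give
\begin{equation*}
\begin{split}
\Ric(\partial_t,\partial_t)&=-\partial_t\tr\,S-|S|^2=-d\,\frac{f''}f-|S_0|^2
\ge\frac{d(\lambda_0-\lambda_1)}{\lambda_0Lt^2}-\frac{C_1^2}{L^2t^2},\\
|\Ric(\partial_t,V)|&=|(\mathrm{div}\,S_0)(V)|\le\frac{C_2}{Lt^2},\\
\Ric(V,V)&=\Ric_{g_t}(V,V)-\big\langle\big(\partial_tS+(\tr\,S)S\big)V,V\big\rangle\\
&\ge\frac{(d-1)(\lambda_0^2-f'^2)+\kappa}{f^2}-\frac{f''}f-\frac{C_2}{Lt^2}
\ge\frac\kappa{\lambda_0^2t^2}-\frac{C_2}{Lt^2},
\end{split}
\end{equation*}
where the last line uses (\ref{e5.1}). For large $L$, the two diagonal terms of $t^2\Ric$ are at least $C_3/L$ and $C_3$, while the mixed term is at most $C_2/L$. So $\Ric>0$ once $C_3^2/L>C_2^2/L^2$.

At both ends $S_0=0$. Divide lengths by $\lambda_0$. The boundary $t=1$ then has metric $h_0$ and principal curvatures $-\lambda_0>-\lambda'$. The boundary $t=\e^L$ has metric $m^2h_1$ with $m=f(\e^L)/\lambda_0$, and principal curvatures $\lambda_1/m>\lambda/m$.
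\end{proof}

\end{document}
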